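\documentclass{llncs}
\usepackage{amssymb,amsmath}
\newtheorem{observation}{Observation}
\newtheorem{conj}{Conjecture}
\newcounter{clm}
\newenvironment{clm}{\refstepcounter{clm}\medskip\par\noindent{\itshape Claim~\theclm.} }{\medskip\par\noindent}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{The linear arboricity conjecture up to an additive constant for graphs of at least polylogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
A \emph{linear forest} is a disjoint union of paths, and the \emph{linear arboricity} $\chi'_l(G)$ of a graph $G$ is the least number of linear forests that partition its edges. If $G$ has maximum degree $\Delta$, then $\chi'_l(G)\geq\Delta/2$. Akiyama, Exoo and Harary conjectured in 1980 that $\chi'_l(G)\leq\left\lceil\frac{\Delta+1}{2}\right\rceil$. Recently, Christoph et al.~\cite{CDG} showed that $\chi'_l(G)\leq\Delta/2+O(\log n)$ for graphs on $n$ vertices. We show that the error term can be replaced by an absolute constant: $\chi'_l(G)\leq\Delta/2+O(1)$ for every graph $G$ on $n$ vertices having $\Delta\geq(\log n)^{200}$. No expansion, regularity or minimum degree condition is required. Along the way, we show that if $\Delta\leq 2k$ and $G$ is the union of $k$ linear forests and a $t$-degenerate graph, then $\chi'_l(G)\leq k+4t+2$. We also show that the vertices of every $d$-regular digraph on $n$ vertices can be partitioned into at most $14n/d$ directed paths.
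\end{abstract}

\section{Introduction}
Unless stated otherwise, graphs are finite and undirected, and have no loops or parallel edges. For a graph $G$, we write $V(G)$ and $E(G)$ for its sets of vertices and edges, $N_G(u)$ and $d_G(u)$ for the neighborhood and the degree of a vertex $u$, and $\Delta(G)$ or just $\Delta$ for its maximum degree. Subscripts are dropped when there is no ambiguity.

A \emph{linear forest} is a graph in which every component is a path. A \emph{$k$-linear coloring} of $G$ assigns one of the colors $1,2,\ldots,k$ to each edge so that the edges of each color form a linear forest. The least $k$ for which there is such a coloring is the \emph{linear arboricity} $\chi'_l(G)$, a parameter due to Harary~\cite{Harary}. A color appears at most twice at a vertex, so $\chi'_l(G)\geq\lceil\Delta/2\rceil$. Akiyama, Exoo and Harary~\cite{AEH} conjectured that this is never far from the truth.

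\begin{conj}[Linear Arboricity Conjecture]\label{con:lac}
Every graph $G$ satisfies $$\chi'_l(G)\leq\left\lceil\frac{\Delta(G)+1}{2}\right\rceil.$$
\end{conj}

Alon~\cite{Alon} proved that $\chi'_l(G)\leq\Delta/2+o(\Delta)$. The error term was reduced to $O(\Delta^{2/3}\log^{1/3}\Delta)$ by Alon and Spencer~\cite{AS}, to $O(\Delta^{2/3-\alpha})$ for some $\alpha>0$ by Ferber, Fox and Jain~\cite{FFJ}, and to $O(\sqrt{\Delta}\log^4\Delta)$ by Lang and Postle~\cite{LP}. For graphs on $n$ vertices, Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{CDG} obtained the error term $O(\log n)$, which is the smallest of these once $\Delta\geq\log^2 n$. The conjecture itself is known for large regular graphs of degree at least $n/2$~\cite{GKO}, for large graphs of minimum degree at least $(1/2+\varepsilon)n$~\cite{GS}, and for binomial random graphs~\cite{DK}. These results rest on Hamilton decompositions or Hamilton covers, which general graphs do not have.

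\subsubsection{Degenerate graphs.}
A graph is \emph{$t$-degenerate} if each of its nonempty subgraphs has minimum degree at most $t$. Basavaraju, Bishnu, Francis and Pattanayak~\cite{BBFP} proved Conjecture~\ref{con:lac} for 3-degenerate graphs, and showed that these graphs have linear arboricity $\lceil\Delta/2\rceil$ when $\Delta\geq 9$. Chen, Hao and Yu~\cite{CHY} obtained the same equality for $t$-degenerate graphs having $\Delta\geq 2t^2-t$. The conjecture was proved for $t$-degenerate graphs by Wdowinski~\cite{Wdowinski} when $\Delta\geq 4t-2$, and by Chen, Hao and Yu~\cite{CHY2} when $\Delta\geq 3t-1$. The conjecture is equivalent to its restriction to regular graphs, where the degeneracy equals $\Delta$. We shall see that graphs of low degeneracy are useful even there: a subgraph of bounded degeneracy can be ignored at the price of a bounded number of colors.

\subsubsection{Our results.}
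Our main result (Theorem~\ref{thm:main}) is that there is an absolute constant $c_0$ such that every graph $G$ on $n$ vertices having $\Delta(G)\geq(\log n)^{200}$ satisfies
$$\chi'_l(G)\leq\frac{\Delta(G)}{2}+c_0.$$
To our knowledge, a bounded error term was not known even when $\Delta\geq n/10$.

The logarithm in~\cite{CDG} has a natural source. Suppose that we remove linear forests from a regular graph one at a time. When the remaining graph has degree $d$, it may be a union of cliques on $d+1$ vertices. A fraction of order $1/d$ of the vertices must then be ends of paths in the next forest, and these fractions add up to order $\log\Delta$. We avoid this loss by shrinking the vertex set along with the degree. We color all the edges at about half of the vertices, and leave on the other half a smaller instance of the same problem (Lemma~\ref{lem:step}). Only a bounded number of edges at each finished vertex stay uncolored, so the uncolored edges from all the steps form a graph of bounded degeneracy. Pushing a problem into smaller and smaller vertex sets is an idea from the method of iterative absorption; see~\cite{BGKLMO}.

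Three tools are needed. In Section~\ref{sec:sparse}, we show how to absorb a graph of bounded degeneracy. In Section~\ref{sec:partition}, we split a regular graph into four parts so that cyclically consecutive parts are joined by bipartite graphs that have a constant fraction of the original degree and are regular up to an additive constant. In Section~\ref{sec:extend}, we extend prescribed linear forests by nearly perfect matchings. This builds on the idea in~\cite{CDG} of performing P\'osa rotations~\cite{Posa} on many path ends and fixing the ends one by one. The new difficulty is that our rotations may not delete prescribed edges. Overcoming it also shows that $d$-regular digraphs can be partitioned into $O(n/d)$ directed paths (Corollary~\ref{cor:digraph}). This was proved for undirected graphs in~\cite{CDG}, while for digraphs the bound $O(n\log d/d)$ was known~\cite{CDGcycles}.

We do not prove Conjecture~\ref{con:lac} itself, and we have not tried to optimize $c_0$ or the exponent $200$. Whether the lower bound on $\Delta(G)$ can be removed remains open.

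\section{Notation and preliminaries}
Logarithms are natural unless a base is shown. The parameter $n$ is an upper bound on the number of vertices. In statements involving $\log n$ it is assumed to be sufficiently large, and $o(\cdot)$ refers to $n\to\infty$. Constants hidden in $O(\cdot)$ are absolute, and those in $O_K(\cdot)$ depend only on $K$.

If $L$ is a set of edges or a subgraph of $G$, then $G-L$ is obtained from $G$ by deleting the edges of $L$. For disjoint vertex sets $Y$ and $Z$, we write $e(Y)$ for the number of edges inside $Y$ and $e(Y,Z)$ for the number between $Y$ and $Z$. For a real function $g$ on the edges of a graph, $\partial g(v)$ is the sum of $g$ over the edges incident to $v$.
\medskip

\noindent\textbf{Sparse sets of edges.} A set of edges is \emph{$t$-sparse} if it has an orientation in which every out-degree is at most $t$. The edge set of a $t$-degenerate graph is $t$-sparse, and a $t$-sparse set forms a $2t$-degenerate graph.
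\medskip

\noindent\textbf{Nearly regular graphs.} For real $d,K\geq 0$, a graph is \emph{$(d,K)$-regular} if all its degrees lie in $[d-K,d+K]$. By Vizing's theorem~\cite{Vizing}, the edges of every graph can be partitioned into $\Delta+1$ matchings.

\begin{observation}\label{obs:vizing}
The edges of a $(d,K)$-regular graph can be partitioned into between $d-K$ and $d+K+1$ matchings. Deleting any $j$ of them leaves a $(d-j,3K+1)$-regular graph.
\end{observation}
\begin{proof}
Use Vizing's theorem, and note that each vertex is missed by at most $2K+1$ of the matchings.\hfill\qed
\end{proof}

The next observation is a standard consequence of the integrality of flows.

\begin{observation}\label{obs:round}
If $H$ is bipartite and $w\colon E(H)\to[0,1]$, then $H$ has a spanning subgraph in which each vertex $v$ has degree $\lfloor\partial w(v)\rfloor$ or $\lceil\partial w(v)\rceil$.
\end{observation}

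\noindent\textbf{Probabilistic tools.} Besides Hoeffding's inequality and the symmetric Lov\'asz Local Lemma (see~\cite{AS}), we use two known results.
\begin{enumerate}
\item[(P1)] (Hypercontractivity~\cite[Theorem~9.23]{ODonnell}.) If $P$ is a polynomial of degree at most 2 in independent uniform signs, and $\sigma^2=\mathbb{E}P^2$, then $\Pr(|P|>t\sigma)\leq\exp(-t/e)$ for all $t\geq 2e$.
\item[(P2)] (Lovett and Meka~\cite{LM}.) Let $a_1,\ldots,a_r\in\R^s$ and $x\in[-1,1]^s$, and let $\kappa_1,\ldots,\kappa_r\geq 0$ satisfy $\sum_j\exp(-\kappa_j^2/16)\leq s/16$. Then there is $x'\in[-1,1]^s$, having at least $s/2$ coordinates in $\{-1,1\}$, such that $|\langle a_j,x'-x\rangle|\leq\kappa_j\|a_j\|_2$ for all $j$.
\end{enumerate}
In~\cite{LM}, these coordinates are arbitrarily close to $\pm1$; the form above follows by compactness.

\section{Absorbing a graph of low degeneracy}\label{sec:sparse}
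In this section, we show that a sparse set of uncolored edges costs few colors, however large its maximum degree is. The last step of the proof is a version of P\'osa's lemma~\cite{Posa}.

\begin{theorem}\label{thm:sparse}
Let $k$ and $t$ be nonnegative integers, and let $\Delta(G)\leq 2k$. If $\chi'_l(G-L)\leq k$ for some $t$-sparse set $L\subseteq E(G)$, then $\chi'_l(G)\leq k+4t+2$.
\end{theorem}
\begin{proof}
Consider all choices of a set $L$, an orientation of $L$ with out-degrees at most $t$, and a $k$-linear coloring of $G-L$. Take one that minimizes $|L|$ and, subject to that, minimizes $\sum_v\max\{0,d^-(v)-3t-1\}$, where $d^-$ denotes in-degree. If all in-degrees are at most $3t+1$, then $L$ has maximum degree at most $4t+1$, and we are done by Vizing's theorem. So suppose that $d^-(p_0)\geq 3t+2$. As $p_0$ has fewer than $2k$ colored edges, some color class $F$ has $d_F(p_0)\leq 1$.

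We describe a \emph{move}, which changes $F$, $L$ and a \emph{current vertex} $p$ satisfying $d_F(p)\leq 1$. Initially $p=p_0$. Take an arc of $L$ from some vertex $q$ to $p$, and call $q$ the \emph{pivot}. By the minimality of $|L|$, the graph $F+pq$ is not a linear forest. If $q$ is on the same path of $F$ as $p$, let $r$ be the neighbor of $q$ on this path in the direction of $p$. Otherwise $d_F(q)=2$, and we let $r$ be either of its neighbors in $F$. Replace $F$ by the linear forest $F+pq-qr$, replace the arc $qp$ of $L$ by the arc $qr$, and make $r$ the current vertex. Moves preserve $|L|$ and all out-degrees. The total effect of a sequence of moves on the in-degrees is to transfer one unit from $p_0$ to the last current vertex.

Let $C$ be the set of vertices that can become current, including $p_0$. From now on, $F$ and $L$ refer to the initial choice. By that choice, every vertex in $C$ has in-degree at least $3t+1$.

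Let $qp$ be an arc of $L$ with $p\in C$. We claim that $q\in C\cup N_F(C)$. Otherwise, no move changes the edges of $F$ at $q$ before $q$ is first used as a pivot, and this first use would put an $F$-neighbor of $q$ in $C$. So $q$ is never a pivot. But then the arc $qp$ is still present when $p$ becomes current, and we can use $q$ as a pivot, which is a contradiction.

Thus at least $(3t+1)|C|$ arcs have their tails in a set of at most $3|C|$ vertices. This is impossible, since out-degrees are at most $t$.\hfill\qed
\end{proof}

\section{Nearly regular bipartite subgraphs}\label{sec:partition}
In a random partition of a $d$-regular graph, degrees between parts deviate from their means by about $\sqrt d$. In this section, we find a partition in which the deviations can be reduced to $O(1)$ by passing to subgraphs.

\subsection{Some preliminary lemmas}
Given a finite set $I$, a \emph{statistic} is a function $a\colon I\times\Z_4\to\R$. Its \emph{error} under a map $\tau\colon I\to\Z_4$ is
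$$\sum_{\beta\in I}\Big(a(\beta,\tau(\beta))-\frac14\sum_{i\in\Z_4}a(\beta,i)\Big).$$
The following lemma combines (P2) with the argument of Beck and Fiala~\cite{BF}. See Bansal~\cite{Bansal} for general results of this kind.

\begin{lemma}\label{lem:round}
Let $\mathcal A$ and $\mathcal B$ be finite families of statistics, and let $N\geq\max\{2,|I|,|\mathcal A|\}$. Suppose that $\sum_{b\in\mathcal B}|b(\beta,i)|\leq D$ for all $\beta$ and $i$. Then there is a map $\tau$ under which each $a\in\mathcal A$ has error $O(\|a\|_2\log^2N)$ and each $b\in\mathcal B$ has error $O(D)$.
\end{lemma}
\begin{proof}
We first prove the analogous statement for vectors in $\R^I$, in which we seek $x\in\{-1,1\}^I$ and the error of $a$ is $\langle a,x\rangle$. Start with $x=0$. Suppose that $s\geq1$ coordinates of $x$ are not yet $\pm1$, and restrict all vectors to these coordinates. Call $b\in\mathcal B$ \emph{large} if its restriction has $\ell_1$-norm more than $32D$. There are at most $s/32$ large vectors. So we can apply (P2) with $\kappa=0$ for the large vectors and $\kappa=4\sqrt{\log(32N)}$ for the vectors in $\mathcal A$. After $O(\log N)$ repetitions, all coordinates are $\pm1$, and the bound for $\mathcal A$ follows. For $b\in\mathcal B$, the value $\langle b,x\rangle$ is zero until $b$ ceases to be large, and changes by at most $64D$ afterwards.

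Now apply this statement twice. First choose between $\{0,1\}$ and $\{2,3\}$ for each $\beta$, replacing each statistic $a$ by the vector with entries $\frac14(a(\beta,0)+a(\beta,1)-a(\beta,2)-a(\beta,3))$. Then choose within the selected pair $\{i,i'\}$, using the entries $\frac12(a(\beta,i)-a(\beta,i'))$. These vectors obey the same norm bounds as the statistics, and the error of a statistic is the sum of the two errors.\hfill\qed
\end{proof}

The next lemma says that errors in weighted degrees can be repaired by small changes to the weights, provided that certain sums of the errors are small. We extract expanders in the manner of Koml\'os and Szemer\'edi~\cite{KS}.

\begin{lemma}\label{lem:route}
Let $\Gamma$ be a bipartite graph on at most $N$ vertices with all degrees in $[\delta,100\delta]$, where $\delta>0$. There is a finite family $\Omega$ of vectors in $\R^{V(\Gamma)}$, satisfying $\sum_{\omega\in\Omega}|\omega(v)|=1$ for every vertex $v$, with the following property. For every $f\in\R^{V(\Gamma)}$, there is $g\colon E(\Gamma)\to\R$ such that
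$$\|g\|_\infty=O\Big(\frac{\|f\|_\infty\log N}{\delta}\Big)\qquad\text{and}\qquad\|f-\partial g\|_\infty\leq\frac4\delta\max_{\omega\in\Omega}|\langle\omega,f\rangle|.$$
\end{lemma}
\begin{proof}
Let $h=\delta/(8\log_2N)$. Call a vertex set $P$ a \emph{core} if $|P|\geq\delta/4$ and $e(Y,P\setminus Y)\geq h|Y|$ for every $Y\subseteq P$ with $|Y|\leq|P|/2$.

Every nonempty set $Z$ with $e(Z)\geq\delta|Z|/4$ contains a core. Indeed, choose a nonempty $P\subseteq Z$ that maximizes $e(P)/|P|-h\log_2|P|$, and let $\alpha=e(P)/|P|$. Then $\alpha\geq\delta/8$, so $|P|\geq\delta/4$. If $Y\subseteq P$ and $|Y|\leq|P|/2$, then $e(Y)\leq(\alpha-h)|Y|$ and $e(P\setminus Y)\leq\alpha|P\setminus Y|$. Hence $e(Y,P\setminus Y)\geq h|Y|$.

Fix a maximal family of disjoint cores. Every set $Z$ of vertices outside these cores has $e(Z)\leq\delta|Z|/4$, so at least $\delta|Z|/2$ edges leave it. By the max-flow min-cut theorem, we can simultaneously send one unit of flow from each vertex outside the cores to their union, with at most $2/\delta$ units on each edge. Decompose this flow into paths, each stopping at its first vertex in a core. For a core $P$ in the family, let $\pi_P(v)$ be the amount sent from $v$ to $P$. If $v$ itself lies in a core, let $\pi_P(v)$ be 1 for that core and 0 for the others. Let $\sigma$ be $1$ on one side of $\Gamma$ and $-1$ on the other, and let $\Omega$ consist of the pointwise products $\sigma\pi_P$.

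We may assume that $\|f\|_\infty=1$. Regard $\sigma(v)f(v)$ as a signed supply at $v$. Move the supplies into the cores by multiplying the paths that start at $v$ by $\sigma(v)f(v)$. Each vertex in a core now holds at most $201$ in absolute value, and a core $P$ holds $\langle\sigma\pi_P,f\rangle$ in total. We next spread this total evenly over $P$. The net amount that has to leave a set $Y\subseteq P$ is at most $402\min\{|Y|,|P\setminus Y|\}$ in absolute value. So, again by the max-flow min-cut theorem, this can be done with at most $402/h$ units on each edge inside $P$.

Let $g(e)$ be the total net flow along $e$ from the positive side to the negative side. The net flow out of $v$ is $\sigma(v)\partial g(v)$. Thus $|f-\partial g|$ is zero outside the cores, and equals $|\langle\sigma\pi_P,f\rangle|/|P|$ on a core $P$.\hfill\qed
\end{proof}

\subsection{A partition into four parts}

\begin{theorem}\label{thm:partition}
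Let $H$ be a $(d,K)$-regular graph on at most $n$ vertices, where $d\geq\log^7n$ and $K\leq\log n$. Let $\Lambda$ be a set of disjoint pairs of vertices, and let $\mathcal T$ be a family of at most $n$ subsets of $V(H)$. Then $V(H)$ has a partition $(V_i)_{i\in\Z_4}$ such that:
\begin{enumerate}
\item[(a)] for each $i$, the bipartite graph formed by the edges of $H$ between $V_i$ and $V_{i+1}$ has a $(d/25,O(K+1))$-regular subgraph $R_i$ with vertex set $V_i\cup V_{i+1}$;
\item[(b)] every pair in $\Lambda$ has exactly one vertex in $V_0\cup V_2$;
\item[(c)] $|T\cap V_i|=|T|/4+O(\sqrt{|T|}\log^2n)$ for all $T\in\mathcal T$ and all $i$.
\end{enumerate}
\end{theorem}
\begin{proof}
A \emph{block} is either a pair in $\Lambda$ or a single vertex that is in no pair. Delete the edges inside blocks; this changes each degree by at most one. We first move all the weight off the edges inside four classes of blocks. The errors made later, when we treat one class at a time, will then be linear in our choices.

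\begin{clm}\label{clm:classes}
We can assign two signs $\chi,\psi\in\{-1,1\}$ to each block, and thereby split $V(H)$ into four \emph{classes}, so that every vertex has at least $d/5$ neighbors in each class and the following holds. Call an edge \emph{crossing} if its ends have different values of $\chi$. There is $x\colon E(H)\to[0,3]$ that is zero on the edges inside classes, is at least 1 on crossing edges, and satisfies $|\partial x(v)-d_H(v)|\leq1$ for all $v$.
\end{clm}
\textit{Proof of claim.}
We correct a random weighting using a signless version of electrical flows. Let $\Gamma$ be a spanning subgraph of $H$ with minimum degree at least $d/3$. Define a symmetric positive definite operator $Q_\Gamma$ on $\R^{V(H)}$ by
$$(Q_\Gamma\varphi)(u)=\varphi(u)+\sum_{v\in N_\Gamma(u)}(\varphi(u)+\varphi(v)).$$
Fix a vertex $u$ and let $\eta=Q_\Gamma^{-1}\mathbf 1_u$. Then
\begin{equation}\label{eq:energy}
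\sum_{ab\in E(\Gamma)}(\eta(a)+\eta(b))^2+\sum_a\eta(a)^2=\langle\eta,Q_\Gamma\eta\rangle=\eta(u)\leq\frac6d.
\end{equation}
To see the inequality, note that each $v\in N_\Gamma(u)$ contributes $(\eta(u)+\eta(v))^2+\eta(v)^2\geq\eta(u)^2/2$ to the left side, so that $\eta(u)\geq d\,\eta(u)^2/6$.

Suppose that the blocks receive independent uniform signs $\xi$. For an edge $e=ab$, write $\xi_e=\xi(a)\xi(b)$. Given fixed numbers $c_e$, let $\varphi=Q_\Gamma^{-1}\partial g$, where $g(e)=c_e\xi_e$. Then $\varphi(u)=\sum_{ab\in E(H)}c_{ab}\xi_{ab}(\eta(a)+\eta(b))$. At most four edges join any two blocks, so
\begin{equation}\label{eq:var}
\mathbb E\,\varphi(u)^2\leq4\sum_{ab\in E(H)}c_{ab}^2(\eta(a)+\eta(b))^2.
\end{equation}

First take $\Gamma=H$, $c_e=1$ and $\xi=\chi$. By (\ref{eq:energy}), (\ref{eq:var}), (P1) and Hoeffding's inequality, we can fix $\chi$ so that $\|\varphi\|_\infty=O(\log n/\sqrt d)$ and each vertex has $(1/2+o(1))d$ neighbors of each sign. Let $\theta=d^{-1/4}$, so that $\|\varphi\|_\infty=o(\theta)$, and define
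$$x'(ab)=1-(1-\theta)(\chi_{ab}-\varphi(a)-\varphi(b)).$$
Then $\partial x'(v)=d_H(v)-(1-\theta)\varphi(v)$. Also, $x'$ is $2+o(1)$ on crossing edges and lies in $[0,2\theta]$ on the other edges.

Next let $\Gamma$ consist of the crossing edges, and take $\xi=\psi$. Let $c_e=0$ for crossing edges and $c_e=x'(e)$ for the others, and call the resulting function $\varphi'$. By (\ref{eq:energy}) and (\ref{eq:var}), we have $\mathbb E\,\varphi'(u)^2=O(\theta^2d\sum_a\eta(a)^2)=O(\theta^2)$. So we can fix $\psi$ so that $\|\varphi'\|_\infty=O(\theta\log n)=o(1)$ and each vertex has $(1/4+o(1))d$ neighbors in each class. Let $x(ab)=x'(ab)+\varphi'(a)+\varphi'(b)$ for crossing edges, and $x(ab)=(1-\psi_{ab})x'(ab)$ for the others. Then $\partial x=\partial x'-\varphi'$, and $x$ has all the required properties. This proves the claim.
\medskip

Form a weighted bipartite graph with eight \emph{nodes} $v_i^+,v_i^-$ ($i\in\Z_4$) for each vertex $v$. For every ordered pair $(u,v)$ of adjacent vertices and every $i$, join $u_i^+$ to $v_{i+1}^-$ by an edge of weight $x(uv)/100$, and call this edge crossing if $uv$ is. Every node has weighted degree $d/100+O(K+1)$.

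Order the vertices in each block. Giving a block the \emph{value} $i$ means putting its first vertex in $V_i$ and its second vertex, if any, in $V_{i+1}$. This ensures (b). When $v$ is put in $V_i$, we keep the nodes $v_i^+$ and $v_i^-$, multiply the weights of their edges by 4, and delete the other six nodes of $v$.

We give values to the blocks of one class at a time. In treating a class $Z$, we shall also change each weight on a crossing edge by $o(1)$, and achieve the following.
\begin{enumerate}
\item[(i)] The weighted degree of each kept node of $Z$ is multiplied by 4, and that of each node outside $Z$ changes by $O(1)$.
\item[(ii)] If $T$ is in $\mathcal T$ or is the neighborhood of a vertex, then $|T\cap Z\cap V_i|=|T\cap Z|/4+O(\sqrt{|T|}\log^2n)$ for all $i$.
\end{enumerate}
An edge has its weight multiplied by 4 at most twice, and crossing edges start with weight at least $1/100$. So all weights stay in $[0,1]$ throughout.

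Let $Z$ be the next class. Let $\Gamma$ be the graph formed by the remaining nodes outside $Z$ and the crossing edges among them. For every $v\notin Z$, there is a class $Z'\neq Z$ whose sign $\chi$ is opposite to that of $v$, and $v$ has at least $d/5$ neighbors in $Z'$. If $Z'$ has already been treated, then by (ii), at least $d/25$ of these neighbors lie in each $V_i$. In either case, the degrees in $\Gamma$ lie in $[d/25,2d]$. Let $\Omega$ be given by Lemma~\ref{lem:route} with $\delta=d/25$.

For a block $\beta\subseteq Z$, a value $i$ and a node $s$ of $\Gamma$, let $f_{\beta,i}(s)$ be 4 times the total weight of the edges from $s$ to those nodes of $\beta$ that the value $i$ keeps. Each node of $\beta$ is kept by exactly one value. Therefore, when values are given to the blocks in $Z$, the change $f(s)$ in the weighted degree of $s$ is exactly the error of the statistic $(\beta,i)\mapsto f_{\beta,i}(s)$. This statistic has $O(d)$ nonzero entries, each $O(1)$. Let $\mathcal A$ consist of these statistics and of those that count the vertices in the sets $T\cap Z\cap V_i$ in (ii). Then $|\mathcal A|=O(n)$. Let $\mathcal B$ consist of the statistics $(\beta,i)\mapsto\langle\omega,f_{\beta,i}\rangle$ for $\omega\in\Omega$. They satisfy
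$$\sum_{\omega\in\Omega}|\langle\omega,f_{\beta,i}\rangle|\leq\|f_{\beta,i}\|_1=O(d).$$

By Lemma~\ref{lem:round}, we can choose the values so that (ii) holds, $\|f\|_\infty=O(\sqrt d\log^2n)$, and $\langle\omega,f\rangle=O(d)$ for all $\omega\in\Omega$. Lemma~\ref{lem:route} now gives a function $g$ on $E(\Gamma)$ such that $\|g\|_\infty=O(\log^3n/\sqrt d)=o(1)$ and $\|f-\partial g\|_\infty=O(1)$. Subtract $g$ from the weights. This gives (i) for the nodes outside $Z$. It also holds for the kept nodes of $Z$, since no edge of positive weight joins two nodes of $Z$, and no edge of $\Gamma$ meets a node of $Z$.

After all four classes are treated, (c) follows from (ii), and every remaining node has weighted degree $d/25+O(K+1)$. For each $i$, the remaining edges of the form $u_i^+v_{i+1}^-$ correspond exactly to the edges of $H$ between $V_i$ and $V_{i+1}$. Observation~\ref{obs:round} now gives (a).\hfill\qed
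\end{proof}

\section{Extending linear forests by matchings}\label{sec:extend}
In this section, we show that a nearly regular graph contains nearly perfect matchings that can be added to prescribed linear forests without creating cycles. We begin with a single matching in a bipartite graph.

\subsection{Bipartite graphs}
Let $R$ be a bipartite graph with sides $A$ and $B$. Let $\Lambda$ be a set of disjoint pairs, called \emph{links}, each having one vertex in $A$ and one in $B$. We regard links as additional edges, which may be parallel to edges of $R$. The words ``neighbor'' and ``adjacent'' refer only to $R$. A matching $M$ of $R$ is \emph{safe} if $M\cup\Lambda$ has no cycle, where two parallel edges count as a cycle. The vertices not covered by $M$ are \emph{exposed}, and $\Exp(M)$ is the set of these vertices.

If $M$ is safe and $p\in A$ is exposed, then the component of $M\cup\Lambda$ containing $p$ is a path starting at $p$, which we call the \emph{path of $p$}. As we follow it from $p$, we enter vertices of $B$ by links and vertices of $A$ by edges of $M$. In particular, distinct exposed vertices of $A$ have disjoint paths.

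The following lemma removes one vertex from a large set of exposed vertices, at the cost of exposing at most three vertices outside a given set $X$.

\begin{lemma}\label{lem:retire}
Let $R$ be $(m,K)$-regular, where $m\geq4$, and let $M$ be a safe matching. Let $S\subseteq A\cap\Exp(M)$ and $X\subseteq V(R)$ satisfy $(2K+7)|X|<m|S|$. Then there are a safe matching $M^*$, a set $S^*\subseteq A\cap\Exp(M^*)$ with $|S^*|=|S|-1$, and a set $Y\subseteq V(R)\setminus X$ with $|Y|\leq3$, such that
$$\Exp(M^*)\subseteq(\Exp(M)\setminus S)\cup S^*\cup Y.$$
\end{lemma}
\begin{proof}
Suppose that the conclusion fails. A \emph{state} is a pair $(M',S')$, where $M'$ is a safe matching and $S'\subseteq A\cap\Exp(M')$. The vertices of $S'$ are \emph{active}. Let $p$ be active, and let $q$ be a neighbor of $p$ that is not on the path of $p$ and is matched to a vertex $r$. The \emph{rotation} with \emph{pivot} $q$ replaces $qr$ by $pq$ in $M'$, and replaces $p$ by $r$ in $S'$. The result is again a state. A \emph{deactivation} removes a vertex from $S'$ without changing $M'$. An exposed vertex that is not active stays exposed and inactive under both operations.

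Call a state \emph{admissible} if it arises from $(M,S)$ by rotations and deactivations. In an admissible state, the active and the deactivated vertices form a set $S''$ of size $|S|$, and $\Exp(M')=(\Exp(M)\setminus S)\cup S''$. Let $X'$ be the set of vertices of $B$ that are in $X$ or are matched by $M$ to a vertex of $X$. Then $|X'|\leq|X|$.

\begin{clm}\label{clm:confined}
Let $p$ be active in an admissible state $(M',S')$. Then $p\in X$, every exposed neighbor of $p$ lies on the path of $p$, and $p$ has at most two neighbors outside $X'$.
\end{clm}
\textit{Proof of claim.}
We show that otherwise the conclusion of the lemma holds with $S^*=S''\setminus\{p\}$. If $p\notin X$, take $M^*=M'$ and $Y=\{p\}$. If $p$ has an exposed neighbor $q$ that is not on its path, take $M^*=M'+pq$ and $Y=\emptyset$. This gives the first two statements for all admissible states.

A vertex $q\in B\setminus X'$ is never a pivot, since the first rotation with pivot $q$ would activate its partner in $M$, which is not in $X$. So $q$ is either exposed in $M'$ or matched to a vertex outside $X$. Moreover, if $q$ is a neighbor of $p$, then it lies on the path of $p$. At most one such neighbor is exposed, as it has to be the last vertex of the path. Suppose that two such neighbors $q$ and $q'$ are matched, to $r$ and $r'$ respectively, with $q$ closer to $p$ on the path. Then $M^*=M'-qr-q'r'+pq'$ is safe, and we can take $Y=\{q,r,r'\}$. This proves the claim.
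\medskip

Fix an admissible state $\sigma=(M',S')$. Call a state \emph{reachable} if it arises from $\sigma$ by rotations alone. Let $C=C(\sigma)$ be the set of vertices that are active in some reachable state. By Claim~\ref{clm:confined}, $C\subseteq X$. Let $D$ be the set of vertices matched by $M'$ to vertices of $C$. All vertices of $C\setminus S'$ are matched, so $|D|=|C|-|S'|$. A rotation replaces one edge between $C$ and $D$ by another with the same end in $D$. So in every reachable state, the vertices matched into $C$ are exactly those of $D$, and the set $M_0$ of matching edges that avoid $C$ is the same. We have the following fact.
\medskip

\noindent$(*)$ {\itshape If $p$ is active in a reachable state, then each neighbor of $p$ outside $D$ lies on the path of $p$.}
\medskip

\noindent For an exposed neighbor, this is part of Claim~\ref{clm:confined}. A matched neighbor that is not on the path can be used as a pivot, and so belongs to $D$.

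For $p\in C$, the \emph{segment} of $p$ is its component in $M_0\cup\Lambda$. This is a path starting at $p$ that contains no other vertex of $C$, so the segments are disjoint. Whenever $p$ is active, its segment is an initial part of its path, and either it is the whole path or it ends at a vertex of $D$. Call $p$ \emph{far} if it has a neighbor that is neither in $D$ nor in its segment. By $(*)$, the segment of a far vertex $p$ ends at a vertex $z(p)\in D$. The vertices $z(p)$ are distinct.

Let $b(p)$ be the number of neighbors of $p$ outside $D$, and let $d_C(z)$ be the number of neighbors of $z$ in $C$. Define
$$\Psi(\sigma)=|C|+|N(C)\cap X'|.$$
Clearly, $0\leq\Psi(\sigma)\leq2|X|$.

\begin{clm}\label{clm:fix}
If $p$ is far, then there is an admissible state $\sigma'$ having $|S'|-1$ active vertices such that $\Psi(\sigma')\leq\Psi(\sigma)-d_C(z(p))-b(p)+2$.
\end{clm}
\textit{Proof of claim.}
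Take a reachable state in which $p$ is active, and deactivate $p$ to obtain $\sigma'$. Let $p'\in C(\sigma')$. Omitting the deactivation, we get a state reachable from $\sigma$ in which the distinct vertices $p$ and $p'$ are both active. In particular, $C(\sigma')\subseteq C$. The paths of $p$ and $p'$ are disjoint, so by $(*)$, these two vertices have no common neighbor outside $D$.

Suppose that $p'$ is adjacent to $z(p)$. As $z(p)$ is on the path of $p$, it is not on the path of $p'$, and we can rotate $p'$ with pivot $z(p)$. The new path of $p$ consists of the segment of $p$ followed by the old path of $p'$. But $p$ is far, so it has a neighbor outside $D$ that was on its old path beyond its segment. This neighbor is not on the new path of $p$, contradicting $(*)$.

Thus $C(\sigma')$ contains none of the $d_C(z(p))$ neighbors of $z(p)$ in $C$. Also, $N(C(\sigma'))$ contains none of the $b(p)$ neighbors of $p$ outside $D$, and at least $b(p)-2$ of these are in $X'$ by Claim~\ref{clm:confined}. This proves the claim.
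\medskip

Starting from $(M,S)$, apply Claim~\ref{clm:fix} for as long as there is a far vertex $p$ with $d_C(z(p))+b(p)>m+K$. Each application lowers $\Psi$ by at least $m-2\geq m/2$, so there are at most $4|X|/m$ applications. Let $\sigma=(M',S')$ be the last state, with $C$ and $D$ as above. We count the edges incident to $C$, grouping $b(p)$ with $d_C(z(p))$ for each far vertex $p$:
$$(m-K)|C|\leq\sum_{z\in D}d_C(z)+\sum_{p\in C}b(p)\leq(m+K)|D|+\sum_{p\in C\text{ not far}}b(p).$$
If $p$ is not far, then the neighbors counted by $b(p)$ lie in its segment, and all but at most two of them lie in $X'$. As segments are disjoint, the last sum is at most $|X'|+2|C|$. Using $|D|=|C|-|S'|$, we get
$$(m+K)|S'|\leq(2K+2)|C|+|X'|\leq(2K+3)|X|.$$
Hence $|S|\leq|S'|+4|X|/m\leq(2K+7)|X|/m$, which is a contradiction.\hfill\qed
\end{proof}

The following corollary is not needed later. A digraph is \emph{$d$-regular} if every vertex has exactly $d$ out-neighbors and $d$ in-neighbors. Disjoint complete digraphs show that the bound is optimal up to the constant.

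\begin{corollary}\label{cor:digraph}
For $d\geq1$, the vertices of every $d$-regular digraph on $n$ vertices can be partitioned into at most $14n/d$ directed paths.
\end{corollary}
\begin{proof}
We may assume that $d\geq4$. Take two copies $v^+\in A$ and $v^-\in B$ of each vertex $v$, joined by a link, and put an edge $u^+v^-$ in $R$ for each arc $uv$. Safe matchings correspond to partitions into directed paths, with one exposed vertex of $A$ for each path. Let $M$ be a largest safe matching and let $S=A\cap\Exp(M)$. If $d|S|>14n$, then Lemma~\ref{lem:retire} with $X=V(R)$ gives a larger safe matching.\hfill\qed
\end{proof}

\subsection{Nearly regular graphs}

\begin{theorem}\label{thm:extend}
Let $K$ be fixed and let $n$ be sufficiently large in terms of $K$. Let $R$ be a $(d,K)$-regular graph on at most $n$ vertices, where $d\geq\log^8n$, and let $j\leq2d/3$. Let $F_1,\ldots,F_j$ be linear forests, possibly having vertices outside $R$, that are edge-disjoint from each other and from $R$. Suppose that each vertex of $R$ has degree at most 1 in each of them. Then $R$ has a $(d-j,O_K(1))$-regular spanning subgraph $R'$ such that
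$$\chi'_l\big(F_1\cup\cdots\cup F_j\cup(R-R')\big)\leq j+O_K(1).$$
\end{theorem}
\begin{proof}
We shall choose edge-disjoint matchings $M_1,\ldots,M_j$ of $R$, one in each round, so that each $F_t\cup M_t$ is a linear forest. Let $R^t=R-(M_1\cup\cdots\cup M_t)$, and let $h_t(v)$ be the number of matchings among $M_1,\ldots,M_t$ that miss $v$. Then $d_{R^t}(v)=d_R(v)-t+h_t(v)\geq\max\{h_t(v),d/4\}$.

\begin{clm}\label{clm:regularize}
If $\sum_{v\in N_R(u)}h_t(v)\leq\gamma d$ for every vertex $u$, then there is a $(4\gamma+1)$-sparse set $L_t\subseteq E(R^t)$ such that $R^t-L_t$ is $(d-t,K+4\gamma+1)$-regular.
\end{clm}
\textit{Proof of claim.}
Let each vertex $v$ send the weight $h_t(v)/d_{R^t}(v)\leq1$ to each of its neighbors in $R^t$. It sends $h_t(v)$ in total, and every vertex receives at most $4\gamma$. Apply Observation~\ref{obs:round} to the bipartite graph of senders and receivers. It follows that each $v$ can select $h_t(v)$ of its neighbors so that no vertex is selected more than $4\gamma+1$ times. Let $L_t$ consist of the corresponding edges, each oriented away from a selected end. A vertex $v$ is incident to between $h_t(v)$ and $h_t(v)+4\gamma+1$ of these edges. This proves the claim.
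\medskip

We control the sums in the claim by an exponential potential. During the rounds we place \emph{marks} on vertices, in such a way that every vertex missed by $M_t$ receives a mark in round $t$. Marks are never removed. Let $\rho(u)$ be the current number of marks on $N_R(u)$, counted with multiplicity. For a constant $\lambda\in(0,1/2]$ that will be chosen in terms of $K$, let
$$\Phi=\sum_{u\in V(R)}(1+\lambda)^{\rho(u)}\qquad\text{and}\qquad y(v)=\sum_{u\in N_R(v)}(1+\lambda)^{\rho(u)}.$$
The values $y(v)$ never decrease, and $\sum_vy(v)\leq2d\,\Phi$. Since $(1+\lambda)^i-1\leq2\lambda i$ for $0\leq i\leq3$, marking a set $Y$ of at most three vertices increases $\Phi$ by at most $2\lambda\sum_{v\in Y}y(v)$. Let $\Phi_t$ be the value of $\Phi$ after round $t$, and let
$$\gamma_t=K+1+\frac{2\log\Phi_t}{\lambda d}.$$
As $\log(1+\lambda)\geq\lambda/2$, the hypothesis of Claim~\ref{clm:regularize} holds with $\gamma=\gamma_t$.

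\begin{clm}\label{clm:round}
There is an absolute constant $c_1\geq1$ with the following property. If $t<j$ and $\gamma_t\leq\frac15\log n$, then round $t+1$ can be carried out so that $\Phi_{t+1}-\Phi_t\leq c_1\lambda\gamma_t\Phi_{t+1}$.
\end{clm}
\textit{Proof of claim.}
Let $\Lambda$ consist of the pairs of distinct vertices of $R$ that are the two ends of a component of $F_{t+1}$. Apply Theorem~\ref{thm:partition} to $R^t-L_t$ and $\Lambda$. The graph $R_0\cup R_2$ that it provides spans $V(R)$, and is bipartite with sides $A=V_0\cup V_2$ and $B=V_1\cup V_3$. It is $(m,K^*)$-regular, where $m=(d-t)/25\geq d/75$ and $K^*=O(\gamma_t)$. Each pair in $\Lambda$ meets both sides, so we can use these pairs as links. If $M$ is a safe matching of $R_0\cup R_2$, then $F_{t+1}\cup M$ is a linear forest. Let $\ell=\lfloor m/(2K^*+7)\rfloor$, so that $\ell\geq1$ and $d/\ell=O(\gamma_t)$.

Start with $M=\emptyset$ and $S=A$. While $s=|S|$ is positive, let $X$ consist of the $s\ell-1$ vertices with the largest current values of $y$, or of all vertices if there are fewer. Apply Lemma~\ref{lem:retire}, replace $M$ and $S$ by $M^*$ and $S^*$, and mark the vertices of $Y$. When $S$ becomes empty, every exposed vertex of $A$ has been marked in this round. Now make a second pass with the sides interchanged, starting from the current matching and $S=B\cap\Exp(M)$. At its end, every exposed vertex has been marked in this round. Let $M_{t+1}$ be the final matching.

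Let $y_1\geq y_2\geq\cdots$ be the values of $y$ at the end of the round, followed by infinitely many zeros. A vertex marked when $|S|=s$ is outside $X$. Since values never decrease, its value at that moment is at most $y_{s\ell}$. There are two passes, and each step marks at most three vertices, so
$$\Phi_{t+1}-\Phi_t\leq12\lambda\sum_{s\geq1}y_{s\ell}\leq\frac{12\lambda}{\ell}\sum_{i\geq1}y_i\leq\frac{24\lambda d}{\ell}\,\Phi_{t+1}.$$
This proves the claim.
\medskip

Let $\gamma^*=(K+2)\exp(4c_1)$ and $\lambda=1/(2c_1\gamma^*)$. Since $\Phi_0\leq n$ and $n$ is large, we have $\gamma_0\leq K+2$ and $\gamma^*\leq\frac15\log n$. If $\gamma_t\leq\gamma^*$, then $c_1\lambda\gamma_t\leq1/2$, and Claim~\ref{clm:round} gives $\log\Phi_{t+1}\leq\log\Phi_t+2c_1\lambda\gamma_t$. Hence $\gamma_{t+1}\leq(1+4c_1/d)\gamma_t$. By induction, all $j$ rounds can be carried out, and $\gamma_t\leq(K+2)(1+4c_1/d)^t\leq\gamma^*$ throughout.

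Let $R'=R^j-L_j$, which is $(d-j,O_K(1))$-regular. The graph $F_1\cup\cdots\cup F_j\cup(R-R')$ has maximum degree at most $2j+O_K(1)$. It is the union of the $j$ linear forests $F_t\cup M_t$ and the $O_K(1)$-sparse set $L_j$. Theorem~\ref{thm:sparse} completes the proof.\hfill\qed
\end{proof}

\begin{corollary}\label{cor:reduce}
Let $K$ be fixed and let $n$ be sufficiently large in terms of $K$. Let $H$ be a $(d,K)$-regular graph on at most $n$ vertices, and let $\max\{d/100,\log^8n\}\leq d'\leq d$. Then $H$ has a $(d',O_K(1))$-regular spanning subgraph $H'$ such that $\chi'_l(H-H')\leq(d-d')/2+O_K(1)$.
\end{corollary}
\begin{proof}
Suppose first that $d'\geq d/2$, and let $j=\lfloor(d-d')/2\rfloor$. Let $F_1,\ldots,F_j$ be $j$ of the matchings in Observation~\ref{obs:vizing}, and apply Theorem~\ref{thm:extend} with $R$ being the rest of $H$. The general case follows by doing this at most seven times.\hfill\qed
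\end{proof}

\section{Linear arboricity of graphs of large maximum degree}
We first show how to finish about half of the vertices of a graph without using any extra color. We then iterate this step to prove the main result.

\subsection{Halving the vertex set}

\begin{lemma}\label{lem:step}
Let $G$ be a graph on at most $n$ vertices having $\Delta(G)\leq2k$, where $k$ is an integer and $\log^9n\leq k\leq n$. Let $\mathcal T$ be a family of at most $n$ subsets of $V(G)$. Then there are a set $U\subseteq V(G)$, an integer $k'=k/50+O(1)$, and a partition of $E(G)$ into:
\begin{enumerate}
\item[(a)] $k$ linear forests, of which the first $k'$ have no edge incident to $U$;
\item[(b)] a graph $G'$ on $U$ having $\Delta(G')\leq2k'$;
\item[(c)] a graph $L$ of maximum degree $O(1)$, each edge of which has an end outside $U$.
\end{enumerate}
Moreover, $|T\cap U|\leq|T|/2+O(\sqrt{|T|}\log^2n)$ for every $T\in\mathcal T$.
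\end{lemma}
\begin{proof}
Take $4k$ disjoint copies of $G$, and for each vertex $v$, add a $(2k-d_G(v))$-regular bipartite graph on its $4k$ copies. A solution for the resulting graph restricts to a solution for $G$. So we may assume that $G$ is $2k$-regular and has at most $4n^2$ vertices. The earlier results will be used with $4n^2$ in place of $n$; the degrees involved are at least $k/25$, which is large enough for this. In this proof, ``nearly $d$-regular'' means $(d,O(1))$-regular.

Apply Theorem~\ref{thm:partition} with $\Lambda=\emptyset$. We obtain parts $V_0,\ldots,V_3$ and edge-disjoint nearly $m$-regular graphs $R_0,\ldots,R_3$, where $m=2k/25$. Let $W=V_0\cup V_1$ and $U=V_2\cup V_3$. The statement about $\mathcal T$ holds. The graph $R_0$ has vertex set $W$, the graph $R_2$ has vertex set $U$, and $R_1\cup R_3$ is a nearly $m$-regular spanning subgraph of $G$ whose edges all join $W$ to $U$. We remove linear forests in four stages.

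\begin{enumerate}
\item The graph $G-(R_0\cup R_1\cup R_2\cup R_3)$ is nearly $(2k-2m)$-regular. By Corollary~\ref{cor:reduce}, we can remove at most $k-5m/4+O(1)$ linear forests from it so that a nearly $(m/2)$-regular graph $J$ remains.

\item Split $J$ into $m/2+O(1)$ matchings, and apply Theorem~\ref{thm:extend} to these matchings with $R=R_1\cup R_3$. At most $m/2+O(1)$ linear forests then cover all of $J\cup R_1\cup R_3$, except for a nearly $(m/2)$-regular graph $P$ between $W$ and $U$.

\item By Corollary~\ref{cor:reduce}, we can remove at most $m/4+O(1)$ linear forests from $R_0$ so that a nearly $(m/2)$-regular graph $P'$ on $W$ remains. These forests have no edge incident to $U$.

\item Let $c$ be an absolute constant, a positive integer to be chosen below, and let $j=\lfloor m/2\rfloor-c$. Split each of $P$ and $P'$ into $m/2+O(1)$ matchings. For $1\leq t\leq j$, let $F_t$ be the union of the $t$-th matching of $P$ and the $t$-th matching of $P'$. The vertices of $U$ have degree at most 1 in $F_t$, and the edges of $F_t$ inside $W$ form a matching, so $F_t$ is a linear forest. Apply Theorem~\ref{thm:extend} with $R=R_2$. At most $j+O(1)$ linear forests then cover all of $F_1\cup\cdots\cup F_j\cup R_2$, except for a nearly $(m-j)$-regular graph $G'$ on $U$.
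\end{enumerate}

None of the constants hidden in these four stages depends on $c$. We have $\Delta(G')\leq m/2+c+O(1)$, and the number of forests used in stages 1, 2 and 4 is at most
$$\Big(k-\frac{5m}4\Big)+\frac m2+\Big(\frac m2-c\Big)+O(1)=k-\frac m4-c+O(1).$$
Let $k'=\lceil m/4+3c/4\rceil$. If $c$ is large enough, then $\Delta(G')\leq2k'$, stage 3 uses at most $k'$ forests, and the other stages use at most $k-k'$ forests. Adding empty forests if necessary, we get (a) and (b). Finally, let $L$ be the union of the matchings of $P$ and $P'$ not used in stage 4. There are $2c+O(1)$ of them, and each of their edges has an end in $W$. This gives (c).\hfill\qed
\end{proof}

\subsection{Maximum degree at least $(\log n)^{200}$}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ such that every graph $G$ on $n$ vertices having $\Delta(G)\geq(\log n)^{200}$ satisfies $\chi'_l(G)\leq\frac{\Delta(G)}2+c_0$.
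\end{theorem}
\begin{proof}
By increasing $c_0$, we may assume that $n$ is large. Let $k=\lceil\Delta(G)/2\rceil$, and note that $k^{1/20}\geq\log^9n$. Let $G_0=G$, $U_0=V(G)$ and $k_0=k$. As long as $k_i>k^{1/20}$, apply Lemma~\ref{lem:step} to the graph $G_i$ on $U_i$, the integer $k_i$, and the sets $N_G(v)\cap U_i$ for $v\in V(G)$. Denote the resulting $U$, $k'$, $G'$ and $L$ by $U_{i+1}$, $k_{i+1}$, $G_{i+1}$ and $L_i$. As $k_i/51\leq k_{i+1}\leq k_i/49$, the process stops at some index $r$, with $k_r\leq k^{1/20}$.

Give the color $a$ to the $a$-th forest from every step $i$ for which $a\leq k_i$. If the color $a$ is also used after step $i$, then $a\leq k_{i+1}$, so its edges from step $i$ lie inside $U_i\setminus U_{i+1}$. Hence forests of the same color from different steps are vertex-disjoint. We thus have a $k$-linear coloring of $G-(L\cup G_r)$, where $L=L_0\cup\cdots\cup L_{r-1}$. Orient each edge of $L_i$ away from an end in $U_i\setminus U_{i+1}$. These vertex sets are disjoint, so $L$ is $O(1)$-sparse.

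It remains to deal with $G_r$. We have $2^{6r}\geq51^r\geq k/k_r\geq k^{19/20}$. So the last statement of Lemma~\ref{lem:step} gives, for every vertex $v$,
\begin{equation}\label{eq:thin}
|N_G(v)\cap U_r|\leq2^{-r}\cdot2k+O(\sqrt k\log^2n)\leq2k^{101/120}+k^{0.6}\leq k^{0.85}.
\end{equation}

Split $G_r$ into at most $2k_r+1\leq3k^{0.05}$ matchings. Give these matchings pairwise disjoint lists of at least $k^{0.95}/4$ colors from $\{1,\ldots,k\}$. Independently for each edge $e$ of $G_r$, choose a uniformly random color $a(e)$ from the list of its matching. Say that $e$ \emph{hits} a vertex $v$ if, in the coloring constructed above, an edge of color $a(e)$ joins $v$ to an end of $e$.

By (\ref{eq:thin}), at most $2k^{0.9}$ edges of $G_r$ can hit a given vertex $v$, and each does so with probability at most $8k^{-0.95}$. So the probability that at least 40 edges hit $v$ is at most $(16k^{-0.05})^{40}=O(k^{-2})$. An edge can hit only the at most $4k$ neighbors of its ends. Hence this event is mutually independent of the corresponding events for all but at most $8k^{1.9}$ other vertices. By the Lov\'asz Local Lemma, we can choose the colors $a(e)$ so that every vertex is hit by fewer than 40 edges.

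For each edge $e$ of $G_r$, uncolor the edges of color $a(e)$ incident to its ends. Each such edge joins an end of $e$ to a vertex hit by $e$, and we orient it away from that vertex. This shows that the newly uncolored edges form an $80$-sparse set. Now give each edge $e$ of $G_r$ the color $a(e)$. Adjacent edges of $G_r$ have disjoint lists, so $e$ forms a component of its color class by itself.

We now have a $k$-linear coloring of all of $G$ except an $O(1)$-sparse set of edges. Since $\Delta(G)\leq2k$, Theorem~\ref{thm:sparse} gives $\chi'_l(G)\leq k+O(1)$.\hfill\qed
\end{proof}

\end{document}
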